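\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[a4paper,scale={.75,.75}]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}

\title{Super-Brownian Motion as a solution to a Time Change Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{60J68, 60H15, 60J80}

\begin{document}

\begin{abstract}
Feller's branching diffusion can be built from a Brownian motion either through a stochastic differential equation or through Lamperti's Time Change Equation (TCE). For its spatial version, super-Brownian motion, the differential equation only makes sense on the line, and its pathwise uniqueness was recently disproved. We determine the dimensions in which the TCE gives a pathwise construction.

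The spatial TCE has one clock at each point of $\R^d$, is driven by a white noise, and describes super-Brownian motion for $d\leq 3$. We prove that its solution is pathwise unique and strong for $d=1,2$, and that for $d=3$ it has no strong solution from any non-zero bounded density. For $d\leq 2$ we also obtain the convergence in probability of an Euler scheme, and uniqueness in law when the branching rate is an arbitrary bounded Borel function of position and local time.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}

Lamperti \cite{La} observed that Feller's branching diffusion is a Brownian motion $B$ whose clock is the area under the diffusion itself: $Z_t=z+B(\int_0^tZ_s\,ds)$. With several types of individuals one needs several clocks. It is then no longer clear that the solution is \emph{strong}, that is, a function of the driving noise. This question goes back to Kurtz \cite{Ku80} (see also \cite[Example 3.8]{Ku14}) and was asked for affine processes by Kallsen \cite{Ka}. Caballero, P\'erez Garmendia and Uribe Bravo \cite{CPU13,CPU17} answered it positively for finite-dimensional affine processes, which include branching processes with finitely many types. We answer it for the basic process with a continuum of types, super-Brownian motion.

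Let $X$ be a weakly continuous process with values in the finite measures on $\R^d$. We say that $X$ has \emph{local time} $U$ if $(t,x)\mapsto U_t(x)$ is continuous and $\int_0^tX_s(dx)\,ds=U_t(x)\,dx$. Given a finite measure $\mu$, put
\[
M_t(\phi)=X_t(\phi)-\mu(\phi)-\tfrac12(U_t,\Delta\phi),\qquad\text{where }(u,\phi)=\int u\phi\,dx .
\]
Let $\HH=\R^d\times[0,\infty)$ and let $\gamma:\HH\to[0,1]$ be Borel. We consider the following martingale problem: for each $\phi\in C_c^\infty(\R^d)$, $M(\phi)$ is a local martingale starting at $0$ with
\begin{equation}\label{E:mp}
\langle M(\phi)\rangle_t=\int_0^t\!\!\int\gamma(x,U_s(x))\,\phi(x)^2\,X_s(dx)\,ds .
\end{equation}
For $\gamma\equiv1$ it characterizes the law of super-Brownian motion started at $\mu$; see \cite[Ch.~II]{Pe}. Let $P_s$ be the heat semigroup and $p_s$ its kernel. Call $\mu$ \emph{regular} if $\int_0^tP_s\mu(x)\,ds$ is finite and continuous in $(t,x)\in[0,\infty)\times\R^d$. This holds if $d=1$ or if $\mu$ has a bounded density. Sugitani \cite{Su} proved that super-Brownian motion has a local time if $d\leq3$ and $\mu$ is regular. There is none for $d\geq4$.

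When $d=1$, super-Brownian motion has a density $u$, which is a weak solution to
\begin{equation}\label{E:spde}
\partial_tu=\tfrac12\Delta u+\sqrt u\,\dot B
\end{equation}
for a space-time white noise $\dot B$ \cite{KS,Re}. Pathwise uniqueness holds for such equations if the noise coefficient is H\"older of order above $3/4$ \cite{MP}. For \eqref{E:spde} it fails among signed solutions, with $\sqrt{|u|}$ as coefficient \cite{MMP}, and the recent preprint \cite{NU} shows that it fails among non-negative solutions too. Xiong \cite{Xi} found a pathwise unique equation for the distribution function of $X_t$, which relies on the order of the line. We know of no pathwise uniqueness theorem for an equation driven by white noise that describes the planar process.

Ram\'irez and Uribe Bravo \cite{RU} showed that sticky Brownian motion, whose stochastic differential equation has no strong solution, is nevertheless the strong solution of a TCE. Their idea is to compare the clocks instead of the processes, because two clocks read the same noise whenever they agree. We apply this idea with the local time $U_t(x)$ as the clock at $x$.

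Let $W$ be a white noise on $\HH$ with intensity $\gamma$, so that $W(h)$ is centered Gaussian with variance $\|h\|^2=\int_\HH h^2\gamma$. The spatial Lamperti equation is
\begin{equation}\label{E:tce}
X_t(\phi)=\mu(\phi)+\tfrac12(U_t,\Delta\phi)+\int_{\R^d}\int_0^{U_t(x)}\phi(x)\,W(dx,dy),\qquad\phi\in C_c^\infty(\R^d).
\end{equation}
In physics, this is the Brownian force model for an elastic interface $U_t$ in a random medium \cite{LW}. Its equivalence in law with super-Brownian motion was pointed out by Le Doussal \cite{LD}.

The last term of \eqref{E:tce} is defined by approximation from above. For $f:\R^d\to[0,\infty]$, let $H(f)=\{(x,y)\in\HH:y\leq f(x)\}$. Let $\St_n$ be the countable set of functions that equal $\infty$ off $[-n,n)^d$ and are constant, with values in $2^{-n}\Z_+$, on each dyadic subcube of side $2^{-n}$. Put $\St=\bigcup_n\St_n$. For a random continuous function $V\geq0$, let $V^{(n)}$ be the least element of $\St_n$ above $V$ and set
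\begin{equation}\label{E:WV}
W_V(h)=\lim_{n\to\infty}W(h\I_{H(f)})\big|_{f=V^{(n)}} .
\end{equation}
Functions on $\R^d$ are viewed as functions on $\HH$ that do not depend on $y$.

\begin{definition}\label{D:sol}
Let $X$ have local time $U$ and put $T_f=\inf\{t:U_t\not\leq f\}$. We call $X$ a \emph{solution} to \eqref{E:tce} driven by $W$ if
\begin{enumerate}[(i)]
\item for each $f\in\St$, the noise outside $H(f)$ is independent of the triple formed by $T_f$, $X_{\cdot\wedge T_f}$ and the noise in $H(f)$;
\item $M_t(\phi)=W_{U_t}(\phi)$ almost surely, for each $t\geq0$ and $\phi\in C_c^\infty(\R^d)$.
\end{enumerate}
The solution is \emph{strong} if it is almost surely equal to a measurable function of $W$.
\end{definition}

Condition (i) is the compatibility condition of \cite{Ku14}: the solution does not anticipate noise that its clocks have not reached. It implies that the limit in (ii) exists (Lemma \ref{L:stop}).

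\begin{theorem}\label{T:main}
Let $d\leq3$, $\gamma\equiv1$ and let $\mu$ be regular. Then \eqref{E:tce} has a solution on some probability space. The law of $(X,W)$ is the same for all solutions, and $X$ is a super-Brownian motion.
\begin{enumerate}[(a)]
\item If $d\leq2$, every white noise $W$ drives exactly one solution, up to indistinguishability. This solution is strong, and $(T_f,X_{\cdot\wedge T_f})$ is a function of the noise in $H(f)$ for each $f\in\St$. The solutions started at regular measures $\mu^1\leq\mu^2$ satisfy $U^1\leq U^2$.
\item If $d=3$ and $\mu\neq0$ has a bounded density, there is no strong solution and pathwise uniqueness fails.
\end{enumerate}
\end{theorem}

The comparison in (a) is a continuum form of Middleton's no-passing rule \cite{Mi}. In \cite{RU}, comparison is proved by examining the first time at which one clock overtakes the other. Our noise is a distribution in $x$, so we use instead that the noise between two clocks is centered and is small where they are close. The following heuristic locates the threshold. Suppose that $U^1-U^2$ changes sign on a scale $r$ with amplitude $a$. The noise feeds this discrepancy at rate $\sqrt{ar^{-d}}$ and diffusion removes it at rate $ar^{-2}$. The largest net rate is of order $r^{2-d}$, so the plane is the critical case.

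The uniqueness proof uses neither the branching property nor duality. It therefore applies to interactions through the branching rate, which a change of measure cannot produce.

\begin{corollary}\label{C:law}
Let $d\leq2$. For every Borel $\gamma:\HH\to[0,1]$ and every finite $\mu$, all solutions to the martingale problem \eqref{E:mp} have the same law.
\end{corollary}

We do not discuss existence for non-constant $\gamma$.

Our second main result concerns an Euler scheme for \eqref{E:tce} with $\gamma\equiv1$. Let $\varrho$ be the law on $\Z^d$ with independent coordinates distributed as $\mathrm{Bin}(4,\frac12)-2$; it is centered with identity covariance. Let $\xi_{x,j}(y)$, for $x,y\in\Z^d$ and $j\geq1$, be independent Poisson variables with means $\varrho(y-x)$. We call $\xi_{x,j}(\cdot)$ the $j$th \emph{instruction} at $x$ and write $|\xi_{x,j}|$ for its total mass. Independently, let $\eta(x)$ be independent Poisson variables with means $\mu_n(x)=n\,\mu\big(n^{-1/2}(x+[0,1)^d)\big)$. Define
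\begin{equation}\label{E:euler}
L_0=0,\qquad L_{k+1}(y)=\eta(y)+\sum_x\sum_{j\leq L_k(x)}\xi_{x,j}(y),\qquad Y_k=L_{k+1}-L_k .
\end{equation}
Then $Y$ is a critical branching random walk in which the $j$th particle at $x$ follows the $j$th instruction at $x$, as with the stacks of Diaconis and Fulton \cite{DF}. Put
\[
X^n_t=\frac1n\sum_xY_{\lfloor nt\rfloor}(x)\,\delta_{x/\sqrt n},\qquad
W^n(h)=\frac1n\sum_{x,j}h\big(xn^{-1/2},jn^{d/2-2}\big)\,(|\xi_{x,j}|-1).
\]
We regard $W$ and $W^n$ as elements of $\R^{\mathbb N}$ by evaluating them on a sequence in $C_c^\infty(\HH)$ that is dense in $L^2$.

\begin{theorem}\label{T:euler}
Let $d\leq3$, $\gamma\equiv1$ and let $\mu$ be regular. Then $(X^n,W^n)$ converges in law to the pair $(X,W)$ of Theorem \ref{T:main}. Suppose also that $d\leq2$ and that the schemes are defined on one probability space, with $W^n\to W$ in probability. Then $X^n$ converges in probability, in the Skorohod topology, to the solution driven by $W$.
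\end{theorem}

Thus, for $d\leq2$, the offspring numbers alone determine the limit; the displacements and the initial positions are forgotten. We prove Theorem \ref{T:main}(b) by showing that the initial positions are not forgotten when $d=3$. That proof also rests on the monotonicity of the clocks.

The paper is organized as follows. Section \ref{S:analysis} studies the noise under a random surface. We then prove monotonicity in Subsection \ref{S:mono}, construct solutions in Subsection \ref{S:exist}, and identify the limit of the scheme in Subsection \ref{S:approx}. Subsection \ref{S:proofs} deduces all the stated results except Theorem \ref{T:main}(b), which is the subject of Subsection \ref{S:three}.

\section{Analysis of the time change equation}\label{S:analysis}

The letter $C$ denotes constants that may change from line to line. Let $(\G_f,f\in\St)$ be an increasing family of complete $\sigma$-fields such that the noise in $H(f)$ is $\G_f$-measurable and the noise outside $H(f)$ is independent of $\G_f$. A \emph{stopping surface} is a random continuous function $V\geq0$ with $\{V\leq f\}\in\G_f$ for all $f\in\St$. The maximum of two stopping surfaces is again one. Set
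\[
\G^n_V=\{A:A\cap\{V^{(n)}=f\}\in\G_f\text{ for all }f\in\St_n\},\qquad\G_V=\bigcap_n\G_V^n .
\]
Since $\{V^{(n)}=f\}\in\G_f$, the $\sigma$-fields $\G^n_V$ decrease with $n$ and increase with $V$. The next lemma is a form of optional sampling on directed sets \cite{KuOS}; compare also the local sets of \cite{SS}.

\begin{lemma}\label{L:stop}
Let $V\leq V'$ be stopping surfaces.
\begin{enumerate}[(a)]
\item If $\|h\|<\infty$, the limit \eqref{E:WV} exists almost surely. Given $\G_V$, the variable $W(h)$ is Gaussian with mean $W_V(h)$ and variance $\|h\I_{H(V)^c}\|^2$. The limit also exists if $h=\phi$ is a bounded function on $\R^d$ with compact support.
\item If $\E(V'-V,1)<\infty$, then $N=W_{V'}-W_V$ extends, by truncation and $L^1$ limits, to all bounded Borel $\phi$ on $\R^d$. We have $\E N(\phi)=0$, and for each $\lambda>0$ there is a variable $\zeta\geq0$ with $\E\zeta^2\leq4$ and
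\[
|N(\phi)|\leq\lambda\,(V'-V,\phi^2)+\zeta/\lambda .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Split according to the value $f$ of $V^{(n)}$. Given $\G_V^n$, the variable $W(h)$ is then Gaussian with mean $W(h\I_{H(f)})$ and variance $\|h\I_{H(f)^c}\|^2$. Since $H(V^{(n)})\downarrow H(V)$, reverse martingale convergence, applied to $W(h)$ and its complex exponentials, proves the claims about $h$. On the event that $V<k$ on the support of $\phi$, the sequences \eqref{E:WV} for $\phi$ and for $\phi\I_{y\leq k}$ eventually agree. This proves (a).

Let $\phi$ have compact support and put $A=(V'-V,\phi^2)$. For $\lambda\in\R$ and $h=\lambda\phi\I_{y\leq k}$, the variable
\[
\frac{\E[e^{W(h)}\mid\G_{V'}]}{\E[e^{W(h)}\mid\G_V]}=\exp\Big(W_{V'}(h)-W_V(h)-\tfrac12\|h\I_{H(V')\setminus H(V)}\|^2\Big)
\]
has mean one. Letting $k\to\infty$, Fatou's lemma and $\gamma\leq1$ give
\begin{equation}\label{E:exp}
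\E\exp\big(\lambda N(\phi)-\lambda^2A/2\big)\leq1,\qquad\lambda\in\R .
\end{equation}
For $\lambda>0$, the variable $\zeta=(\lambda|N(\phi)|-\lambda^2A/2)^+$ therefore satisfies $\PP(\zeta>a)\leq2e^{-a}$, so $\E\zeta^2\leq4$. Optimizing in $\lambda$ gives $\E|N(\phi)|\leq3\sqrt{\E A}$. This yields the extension, and \eqref{E:exp} persists by Fatou's lemma. Finally, Jensen's inequality in \eqref{E:exp} gives $\lambda\,\E N(\phi)\leq\lambda^2\,\E A/2$ for all real $\lambda$, so $\E N(\phi)=0$.
\end{proof}

We recall some standard consequences of \eqref{E:mp}. By truncation it holds for all $\phi\in C_b^2$. Hence $X(1)$ is a non-negative local martingale, $\E X_t(1)\leq\mu(1)$, and each $M(\phi)$ is a square-integrable martingale. As in \cite[Section II.5]{Pe}, $M$ extends to an orthogonal martingale measure. Define
\[
I_t(h)=\int_0^t\!\!\int h(x,U_s(x))\,M(ds,dx).
\]
Since $X_s(dx)\,ds=d_sU_s(x)\,dx$, a change of variable gives, for Borel $g\geq0$,
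\begin{equation}\label{E:cov}
\int_0^t\!\!\int g(x,U_s(x))\,X_s(dx)\,ds=\int_{H(U_t)}g .
\end{equation}
In particular, $\langle I(h)\rangle_t=\|h\I_{H(U_t)}\|^2$.

\begin{proposition}\label{P:law}
Every solution to \eqref{E:tce} solves the martingale problem \eqref{E:mp}, and
\begin{equation}\label{E:joint}
\E\big[e^{iW(h)}\mid X_s,\,s\leq t\big]=\exp\Big(iI_t(h)-\tfrac12\|h\I_{H(U_t)^c}\|^2\Big).
\end{equation}
In particular, the law of $X$ determines that of $(X,W)$.
\end{proposition}

\begin{proof}
Let $\G_f$ be generated by the triple in Definition \ref{D:sol}. This family is increasing. As $\{U_t\leq f\}=\{t\leq T_f\}$, each $U_t$ is a stopping surface and $X$ is adapted to $(\G_{U_t})$. By Lemma \ref{L:stop}(a), $J_t(h)=W_{U_t}(h)$ and $J_t(h)^2-\|h\I_{H(U_t)}\|^2$ are martingales. The first is continuous in $L^2$, so we may pass to the usual augmentation and to a c\`adl\`ag version.

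As long as $U<k$ on the support of $\phi$, we have $M(\phi)=J(\phi\I_{y\leq k})$. Together with \eqref{E:cov}, this proves \eqref{E:mp}. By polarization,
\[
\langle J(h),M(\phi)\rangle_t=\int_0^t\!\!\int(h\gamma)(x,U_s(x))\,\phi(x)\,X_s(dx)\,ds .
\]
This identity extends from $\phi$ to predictable integrands, so $\langle J(h),I(h)\rangle=\langle J(h)\rangle=\langle I(h)\rangle$. Both martingales start at $0$, and hence $J(h)=I(h)$. Now \eqref{E:joint} follows from Lemma \ref{L:stop}(a), because its right-hand side is a function of $(X_s,s\leq t)$.
\end{proof}

\subsection{Monotonicity and Uniqueness}\label{S:mono}

\begin{proposition}\label{P:mono}
Let $d\leq2$. Let $X^1$ and $X^2$ be solutions driven by $W$, started at $\mu^1\leq\mu^2$, and conditionally independent given $W$. Then $U^1\leq U^2$ almost surely.
\end{proposition}

\begin{proof}
Condition (i) says that the conditional law of $(T^i_f,X^i_{\cdot\wedge T^i_f})$ given $W$ depends only on the noise in $H(f)$. By conditional independence, the same is true jointly for $i=1,2$. We may therefore let $\G_f$ be generated by both triples. Then $U^1_t$, $U^2_t$ and $V_t=U^1_t\vee U^2_t$ are stopping surfaces.

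\emph{Step 1: the noise between the clocks.} Put $Z=U^1-U^2$, $\nu=\mu^2-\mu^1$ and $N=M^1-M^2$. Write $P_sN_t(x)=N_t(p_s(x-\cdot))$. For $s>0$, the function $P_sZ_t(x)$ is $C^1$ in $(t,s)$, and the definition of $M^i$ gives
\begin{equation}\label{E:transport}
\partial_tP_sZ_t=\partial_sP_sZ_t-P_s\nu+P_sN_t .
\end{equation}
We have $N_t=N^+_t-N^-_t$, where $N^+_t=W_{V_t}-W_{U^2_t}$ and $N^-_t=W_{V_t}-W_{U^1_t}$. The corresponding gaps $V_t-U^2_t$ and $V_t-U^1_t$ are the positive and negative parts $Z^+_t$ and $Z^-_t$. Since $p_s\leq s^{-d/2}$, Lemma \ref{L:stop}(b) gives, for fixed $t,s,x,\lambda$,
\begin{equation}\label{E:Npm}
\E P_sN_t^\pm(x)=0,\qquad|P_sN^\pm_t(x)|\leq\lambda s^{-d/2}P_s(Z_t^\pm)(x)+\zeta^\pm/\lambda,\qquad\E(\zeta^\pm)^2\leq4 .
\end{equation}
Omitting $(t,x)$ from the notation, define
\[
q_s=P_s(Z^+)\wedge P_s(Z^-)=P_s(Z^+)-(P_sZ)^+,\qquad
R_s=\I_{P_sZ\leq0}|P_sN^+|+\I_{P_sZ>0}|P_sN^-| .
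\]
Subtracting the centered variable $P_sN^+$ shows that $\E[\I_{P_sZ>0}P_sN]\leq\E R_s$. Moreover, $q_s=P_s(Z^+)$ on $\{P_sZ\leq0\}$ and $q_s=P_s(Z^-)$ on $\{P_sZ>0\}$. Hence, for each $\lambda>0$,
\begin{equation}\label{E:R}
R_s\leq\lambda s^{-d/2}q_s+\zeta/\lambda,\qquad\E\zeta^2\leq16 .
\end{equation}

\emph{Step 2: a differential inequality in the scale $s$.} Fix $T>0$. Let $w$ be the probability density proportional to $\exp(-\sqrt{1+|x|^2})$, so that $|\Delta w|\leq Cw$. Let $\mathbf m$ be the finite measure $\PP\otimes dt\otimes w\,dx$ on $\Omega\times[0,T]\times\R^d$, and put
\[
Q(s)=\int q_s\,d\mathbf m,\qquad\psi(s)=\int P_s(Z^+)\,d\mathbf m,\qquad G(s)=\int\I_{P_sZ>0}\,P_sN\,d\mathbf m .
\]
Moving $P_s$ onto $w$ shows that $|\psi'|\leq C\psi$, with $C$ independent of $T$. Strong continuity of $P_s$ on $L^1$ gives $Q(0+)=0$. Since $\E X^i_t(1)\leq\mu^i(1)$, all terms of \eqref{E:transport} are bounded in $L^1(\mathbf m)$, locally uniformly in $s>0$. In particular, $Q$ is locally Lipschitz. Multiply \eqref{E:transport} by $\I_{P_sZ>0}$, integrate, and use $\nu\geq0$. For almost every $s$, we get
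\begin{equation}\label{E:key}
\E\big((P_sZ_T)^+,w\big)+Q'(s)\leq\psi'(s)+G(s).
\end{equation}
Integrating \eqref{E:R} and optimizing in $\lambda$ yields
\begin{equation}\label{E:G}
G(s)\leq4\sqrt{Ts^{-d/2}Q(s)} .
\end{equation}
Thus $Q^*(s)=\sup_{r\leq s}Q(r)$ satisfies $Q^*(s)\leq Cs+Cs^{1-d/4}\sqrt{Q^*(s)}$ for $s\leq1$. As $d\leq2$,
\begin{equation}\label{E:Q}
Q(s)\leq Cs,\qquad s\leq1 .
\end{equation}

\emph{Step 3: $\limsup_{s\to0}G(s)\leq0$.} For $d=1$, this follows from \eqref{E:G} and \eqref{E:Q}. For $d=2$ we need one more fact, proved below.

\begin{lemma}\label{L:plane}
If $d=2$, then $q_s/s\to0$ in $\mathbf m$-measure as $s\to0$.
\end{lemma}

Given $\ep>0$, apply \eqref{E:R} with $\lambda=\ep^{-1/2}$ on $\{q_s\leq\ep s\}$ and with $\lambda=\ep^{1/2}$ on its complement. By \eqref{E:Q} and the Cauchy--Schwarz inequality,
\[
G(s)\leq C\ep^{1/2}+C\ep^{-1/2}\,\mathbf m(q_s>\ep s)^{1/2}.
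\]
Let $s\to0$ and then $\ep\to0$.

\emph{Step 4: conclusion.} Average \eqref{E:key} over $s\in(0,\delta)$, discard $Q(\delta)/\delta\geq0$ and let $\delta\to0$. We obtain
\[
\E(Z_T^+,w)\leq C\int_0^T\E(Z_t^+,w)\,dt\qquad\text{for all }T>0 .
\]
By Gronwall's lemma and continuity, $Z^+\equiv0$.
\end{proof}

The proof of Lemma \ref{L:plane} uses a device familiar from De Giorgi's iteration: a function that vanishes on most of a cylinder has an $L^1$ average much smaller than its $L^2$ average.

\begin{proof}[Proof of Lemma \ref{L:plane}]
If $Z_t(x)\neq0$, one of the integrable functions $Z_t^\pm$ vanishes near $x$, so $q_s/s\to0$. It remains to show that $P_s|Z|/s\to0$ in measure on $\{Z=0\}$.

Set $Z_u=0$ for $u<0$. For fixed $t>0$ and $x$, define
\[
\mathcal A_sF=\frac1s\int_{t-s}^tP_sF_u(x)\,du,\qquad a_s=\frac{\mathcal A_s|Z|}s,\qquad\theta_s=(\mathcal A_s\I_{Z\neq0})^{1/2}.
\]
By Lebesgue's density theorem for parabolic cylinders, $\theta_s\to0$ at $\mathbf m$-almost every point of $\{Z=0\}$. By the Hardy--Littlewood maximal theorem, $\sup_sP_s\nu(x)<\infty$ for almost every $x$. So, for almost every $(t,x)$, this supremum is finite and $\theta_s\to0$ almost surely on $\Omega_0=\{Z_t(x)=0\}$. Fix such a point.

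Let $s<t/4$ and $u\in[t-s,t]$. By \eqref{E:transport}, the derivative of $r\mapsto P_rZ_{u-r}$ is $P_r\nu-P_rN_{u-r}$. Integrate it from $0$ to an endpoint in $[s,2s]$ and average over that endpoint. Bound $|P_rN_{u-r}|$ by \eqref{E:Npm} with $\lambda=\ep\sqrt{r/s}$, where $\ep>0$ will be chosen below. This gives, pointwise on $\R^2$,
\begin{equation}\label{E:four}
|Z_u|\leq\frac1s\int_s^{2s}P_r|Z_{u-r}|\,dr+\int_0^{2s}P_r\nu\,dr
+\ep\int_0^{2s}P_r|Z_{u-r}|\frac{dr}{\sqrt{rs}}+\frac s\ep\int_0^{2s}\zeta_{u,r}\frac{dr}{\sqrt{rs}} .
\end{equation}
Here $\zeta_{u,r}=(\lambda|P_rN_{u-r}|-\lambda^2r^{-1}P_r|Z_{u-r}|)^+$ is jointly measurable and $\E\zeta_{u,r}(y)^2\leq16$.

For $r\leq2s$ and a finite measure $\rho$ on $\R^2$, we have
\[
P_sP_r\rho\leq4P_{4s}\rho,\qquad\big(P_s[(P_r\rho)^2]\big)^{1/2}\leq\sqrt{8s/r}\;P_{4s}\rho .
\]
The second bound follows from Minkowski's inequality and $p_r^2=p_{r/2}/(4\pi r)$. Multiply \eqref{E:four} by $\I_{Z_u\neq0}$ and apply $s^{-1}\mathcal A_s$. For the third term, use the first bound. For the other three, use the Cauchy--Schwarz inequality, which produces a factor $\theta_s$, and then use the second bound on the first two terms. The result is
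\[
a_s\leq C_0(\theta_s+\ep)\,a_{4s}+b_s,\qquad b_s=\theta_s\big(C_0P_{4s}\nu(x)+\bar\zeta_s/\ep\big),
\]
where $C_0$ is an absolute constant and $\E\bar\zeta_s^{\,2}\leq C$. Take $\ep=1/(4C_0)$. Since $\theta_s\leq1$, the quantity $\E[b_s;\Omega_0]$ is bounded and tends to $0$ with $s$.

For $\delta<t/4$, let $\Omega_\delta$ be the part of $\Omega_0$ on which $\theta_s\leq\ep$ for all $s\leq\delta$. Given $s\leq\delta$, let $k$ be the first integer with $4^ks>\delta$. On $\Omega_\delta$,
\[
a_s\leq2^{-k}a_{4^ks}+\sum_{j<k}2^{-j}b_{4^js}.
\]
As $\E a_r$ is bounded for $r\in[\delta,4\delta]$, we get $\E[a_s;\Omega_\delta]\to0$. Since $\Omega_\delta\uparrow\Omega_0$ almost surely as $\delta\downarrow0$, we have $a_s\to0$ in probability on $\Omega_0$.

Finally we remove the average in time. For fixed $\omega$ and $x$, let $\chi$ be the indicator of $\{t\in(0,T]:Z_t(x)=0\}$. By Fubini's theorem,
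\[
\int\chi(u)\Big(1\wedge\frac{P_s|Z_u|(x)}s\Big)du\leq\int\chi(t)\big(1\wedge a_s(t,x)\big)\,dt+\sup_{r\leq s}\|\chi-\chi(\cdot+r)\|_{L^1}.
\]
After integration against $\PP\otimes w\,dx$, both terms tend to $0$ by bounded convergence.
\end{proof}

\subsection{Existence}\label{S:exist}

The following is the analogue, for a continuum of clocks, of the Dambis--Dubins--Schwarz and Knight theorems.

\begin{proposition}\label{P:exist}
Every solution $X$ to the martingale problem \eqref{E:mp} solves \eqref{E:tce} for a white noise $W$ defined on an extension of the probability space.
\end{proposition}

\begin{proof}
Let $(\F_t)$ be the usual filtration of $X$ and let $W'$ be an independent white noise with intensity $\gamma$. Define
\[
W(h)=I_\infty(h)+W'(h\I_{H(U_\infty)^c}),
\]
the last integral being taken conditionally on $X$. The martingale $\exp(iI(h)+\frac12\langle I(h)\rangle)$ is bounded. Condition first on $X$ and then apply optional stopping. For every stopping time $S\leq\infty$, this gives
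\begin{equation}\label{E:knight}
\E[e^{iW(h)}\mid\F_S]=\exp\Big(iI_S(h)-\tfrac12\|h\I_{H(U_S)^c}\|^2\Big).
\end{equation}
The choice $S=0$ shows that $W$ is a white noise with intensity $\gamma$.

Next take $S=T_f$, so that $H(U_S)\subset H(f)$. If $h_1$ vanishes off $H(f)$ and $h_2$ vanishes on $H(f)$, then $I_S(h_2)=0$ and
\[
\E[e^{iW(h_1+h_2)}\mid\F_S]=e^{-\|h_2\|^2/2}\,\E[e^{iW(h_1)}\mid\F_S].
\]
This proves (i).

Finally take $S=t$ and let $n$ be so large that $[-n,n)^d$ contains the support of $\phi$. On the event $\{U_t^{(n)}=f\}\in\F_t$, we have $I_t(\phi\I_{H(f)})=M_t(\phi)$, since the bracket of the difference vanishes. By \eqref{E:knight}, on this event $W(\phi\I_{H(f)})-M_t(\phi)$ is conditionally centered Gaussian with variance at most $(U_t^{(n)}-U_t,\phi^2)$. The latter tends to $0$, which proves (ii).
\end{proof}

\subsection{Approximation}\label{S:approx}

We use Watanabe's theorem, which states that $X^n$ converges in law, in the Skorohod topology, to super-Brownian motion started at $\mu$ (see \cite{Wa}, and \cite{LZ} for the lattice form). Convergence of the local times is studied in \cite{LZ}; we include the simple $L^2$ version that we need.

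\begin{proposition}\label{P:approx}
Let $d\leq3$, $\gamma\equiv1$ and let $\mu$ be regular. Then $(X^n,W^n)$ converges in law to $(X,W)$, where $X$ is a super-Brownian motion and \eqref{E:joint} holds.
\end{proposition}

\begin{proof}
Fix $t>0$ and $h\in C_c^\infty(\HH)$, and let $B$ be a ball such that $h$ is supported in $B\times[0,\infty)$. Put $U^n_s(x)=n^{d/2-2}L_{\lfloor ns\rfloor}(\lfloor\sqrt n\,x\rfloor)$. We associate with the $j$th instruction at $x$ the cell $n^{-1/2}(x+[0,1)^d)\times n^{d/2-2}(j-1,j]$. These cells have volume $n^{-2}$ and their diameters tend to $0$. Those of the instructions used by time $s$ tile $H(U^n_s)$.

\emph{Step 1: local times.} Let $\Xi_0=\eta$ and $\Xi_i=Y_i-\varrho*Y_{i-1}$ for $i\geq1$. Given the past, the variables $Y_i(y)$ are independent and Poisson. Hence the Fourier transforms $\hat\Xi_i(\kappa)$ are orthogonal in $L^2(\PP)$, with $\E|\hat\Xi_0|^2\leq Cn^2$ and $\E|\hat\Xi_i|^2=n\mu(1)$ for $i\geq1$. Also $0\leq\hat\varrho(\kappa)\leq e^{-|\kappa|^2/2}$ on $[-\pi,\pi]^d$. From $\hat L_k=\sum_{i<k}\hat\Xi_i\sum_{l<k-i}\hat\varrho^{\,l}$ we get
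\[
\E|\hat L_k(\kappa)|^2\leq Cn^2\min(n,|\kappa|^{-2})^2,\qquad k\leq nt .
\]
By Parseval's identity, for $s\leq t$ and $v\in n^{-1/2}\Z^d$, we have $\E\|U^n_s\|_{L^2}^2\leq C$ and
\[
\E\|U^n_s(\cdot+v)-U^n_s\|^2_{L^2}\leq C\int_{\R^d}|e^{i\kappa\cdot v}-1|^2\min(1,|\kappa|^{-4})\,d\kappa\leq C|v|^{1/2}.
\]
For other $v$, the left-hand side is a convex combination of its values at the neighboring lattice points. Therefore $\E\|U^n_s-P_\delta U^n_s\|_{L^2}^2\leq C(\delta^{1/4}+n^{-1/4})$.

For fixed $\delta>0$, the difference $P_\delta U^n_s-\int_0^sP_\delta X^n_r\,dr$ tends to $0$ in probability in $C^3_b$. It follows that any finite number of the functions $U^n_s$ converge in law in $L^2(B)$ to the corresponding $U_s$, jointly with $X^n$.

\emph{Step 2: the used instructions.} Let $I^n$ be the part of the sum $W^n(h)$ with $j\leq L_{\lfloor nt\rfloor}(x)$. Take a partition $0=t_0<\dots<t_l=t$ and put $\phi^n_i(x)=h(x,P_\delta U^n_{t_i}(x))$. Define $\tilde I^n$ like $I^n$, but give the weight $\phi_i^n(x/\sqrt n)$ to the instructions at $x$ used between $t_i$ and $t_{i+1}$. All weights are known before the instruction is read, so
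\begin{equation}\label{E:err}
\E(I^n-\tilde I^n)^2=\E\sum_i\int_B\int_{U^n_{t_i}(x)}^{U^n_{t_{i+1}}(x)}\big(h(x,y)-\phi^n_i(x)\big)^2\,dy\,dx+o(1).
\end{equation}
The sum is at most $C\int_BU^n_t$, which is bounded in $L^2(\PP)$. By Step 1, \eqref{E:err} converges to the same expression written with $U$ and $\phi_i(x)=h(x,P_\delta U_{t_i}(x))$. By \eqref{E:cov}, that expression equals $\E(I_t(h)-\tilde I)^2$, where $\tilde I=\sum_i(M_{t_{i+1}}-M_{t_i})(\phi_i)$. Since $U$ is continuous, it tends to $0$ with $\delta$ and the mesh of the partition.

For fixed $\delta$ and a fixed partition, the $C^3$ norms of the $\phi^n_i$ are bounded in probability. Taylor's formula gives
\[
\tilde I^n=\sum_i\Big(X^n_{t_{i+1}}(\phi^n_i)-X^n_{t_i}(\phi^n_i)-\tfrac12\int_{t_i}^{t_{i+1}}X^n_s(\Delta\phi^n_i)\,ds\Big)+o_\PP(1).
\]
Indeed, the martingale due to the displacements has conditional variance at most $Cn^{-1}\|\nabla\phi^n_i\|_\infty^2X^n_{t_i}(1)$ on the $i$th interval. Thus $\tilde I^n$ converges in law to $\tilde I$, jointly with $X^n$ and $U^n_t$. Consequently $(X^n,U^n_t,I^n)$ converges in law to $(X,U_t,I_t(h))$.

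\emph{Step 3: the unused instructions.} Given $\eta$ and the instructions used by time $t$, the others are independent with their original laws. The sum $W^n(h)$ has $O(n^2)$ terms with weights $O(1/n)$. Its conditional characteristic function is therefore
\[
\exp\Big(iI^n-\tfrac12\|h\I_{H(U^n_t)^c}\|^2\Big)+o(1),
\]
with a uniform error. The sequence $(X^n,W^n)$ is tight, and by Step 2 each limit point satisfies \eqref{E:joint}. This determines its law.
\end{proof}

\section{Application to super-Brownian motion}

\subsection{Existence, Uniqueness and Approximation}\label{S:proofs}

\begin{proof}[Proof of Corollary \ref{C:law} and of Theorem \ref{T:main}, except (b)]
Sugitani's theorem and Proposition \ref{P:exist} provide a solution when $\gamma\equiv1$. By Proposition \ref{P:law}, every solution is then a super-Brownian motion and the law of $(X,W)$ is unique.

Now let $d\leq2$ and let $\gamma$ be arbitrary. We follow the argument of Yamada and Watanabe, as in \cite{Ku14}. Take two solutions started at $\mu$, possibly on different spaces. Being a solution is a property of the law of $(X,W)$. So we can realize both with the same $W$, conditionally independently given $W$. Two applications of Proposition \ref{P:mono} give $U^1=U^2$, and hence $X^1=X^2$. Two conditionally independent variables can be almost surely equal only if their conditional laws are the same Dirac mass. There is thus one measurable map $F$ such that $X=F(W)$ almost surely for every solution. With Proposition \ref{P:exist}, this proves Corollary \ref{C:law}.

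For $\gamma\equiv1$ and any white noise $W$, the pair $(F(W),W)$ has the law of a solution, so $F(W)$ is the unique solution driven by $W$. By (i), the conditional law of $(T_f,X_{\cdot\wedge T_f})$ given $W$, which is a Dirac mass, depends only on the noise in $H(f)$. Finally, functions of $W$ are conditionally independent given $W$, so Proposition \ref{P:mono} gives the comparison.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:euler}]
The first assertion follows from Propositions \ref{P:law} and \ref{P:approx}. Under the additional hypotheses, $(X^n,W)$ converges in law to $(F(W),W)$. Given $\ep>0$, Lusin's theorem provides a closed set $\Gamma$ on which $F$ is continuous, with $\PP(W\notin\Gamma)<\ep$. The set $\{(x,\omega):\omega\in\Gamma,\ \operatorname{dist}(x,F(\omega))\geq\ep\}$ is closed and is null for the limit law. Hence $\limsup_n\PP(\operatorname{dist}(X^n,F(W))\geq\ep)\leq\ep$.
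\end{proof}

\subsection{Extra randomness in dimension three}\label{S:three}

Let $d=3$ and let $\mu\neq0$ have a bounded density. Run \eqref{E:euler} twice with the \emph{same instructions}, from independent copies $\eta^1$ and $\eta^2$ of $\eta$. Denote the two systems by $(L^i,Y^i,X^{i,n})$. Let $\mathcal D_r$ be the partition of $\R^3$ into the cubes $r(k+[0,1)^3)$, $k\in\Z^3$.

\begin{proposition}\label{P:three}
There is $t>0$ such that, as $n\to\infty$ along the powers of $4$,
\[
\limsup_n\;\E\sum_{D\in\mathcal D_{\sqrt t}}X^{1,n}_t(D)\wedge X^{2,n}_t(D)\leq\tfrac12\mu(1).
\]
\end{proposition}

The proof goes as follows. A long-lived family leaves a trace in the local time around its ancestor at every scale. By monotonicity, the traces of both systems appear in the system started at $\eta^1+\eta^2$. In dimension three, one branching random walk rarely has two such traces close to each other.

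\begin{proof}
Let $L$ solve \eqref{E:euler} from $\eta^1+\eta^2$, again with the same instructions. By induction on $k$,
\begin{equation}\label{E:dom}
L^1_k\vee L^2_k\leq L_k\qquad\text{for all }k .
\end{equation}
In each of the three systems, assign the instructions to the particles of a site in a non-anticipating order. Each system is then a Poisson superposition of independent \emph{families}, one for each initial particle.

We will choose $K\geq1$, then $A\geq K$, and then $t$, a small power of $4$. Constants $C$ depend on none of these. Let $\beta=\sqrt t\,\|d\mu/dx\|_\infty$, which we assume to be at most $1$. Write $nt=4^J$ and, for $0\leq j\leq J$, put
\[
m_j=4^{J-j},\qquad r_j=2^{j/5}\sqrt{m_j},\qquad v_j=2^{-j/5}m_j^2/K .
\]
Then $r_0=\sqrt{m_0}$, $r_J=m_0^{1/10}$, $r_j\leq r_{j-1}\leq2r_j$ and $\mu_n\leq\beta/\sqrt{m_0}$. The total mass of $\mu_n$ is $\Lambda=n\mu(1)$. Balls $B(z,r)$ are closed.

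\emph{Step 1: one family.} Let $Y^z$ and $L^z$ describe a family with ancestor at $z$. The total mass $|Y^z_k|$ is a critical Galton--Watson process with unit offspring variance. Thus $\E[|Y^z_k||Y^z_l|]=1+k\wedge l$ and, by Kolmogorov's estimate, $\PP(|Y^z_k|>0)\leq C/(k+1)$. Given the genealogy, a particle of generation $k$ lies outside $B(z,r)$ with probability at most $3k/r^2$. Therefore
\[
\E\big[|Y^z_l|\,L^z_m(B(z,r)^c)\big]\leq3m^3/r^2 .
\]
Call the family \emph{$a$-confined} if $L^z_{m_j}(B(z,ar_j)^c)\leq v_j$ for all $j$. By Markov's inequality, for every $l$,
\begin{equation}\label{E:conf}
\E\big[|Y^z_l|;\text{ not $a$-confined}\big]\leq\sum_j3K2^{-j/5}a^{-2}\leq CKa^{-2}.
\end{equation}
Call the family \emph{large} if $|L^z_{m_j}|\geq4v_j$ for all $j$. If this fails at $j$, then $|Y^z_k|\leq8v_j/m_j$ for some $k$ with $\lfloor m_j/2\rfloor\leq k<m_j$. Stopping the martingale $|Y^z|$ at the first such $k$ gives
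\begin{equation}\label{E:large}
\E\big[|Y^z_{m_0}|;\text{ not large}\big]\leq\sum_j\frac{8v_j}{m_j}\,\PP\big(|Y^z_{\lfloor m_j/2\rfloor}|>0\big)\leq\frac CK .
\end{equation}

\emph{Step 2: marked sites.} Call a site $x$ \emph{marked} if $L_{m_j}(B(x,Kr_j))\geq3v_j$ for all $j$. By \eqref{E:dom}, the ancestor of a large $K$-confined family of system $1$ or $2$ sits at a marked site. Call a cube $D\in\mathcal D_{r_0}$ \emph{split} if there are two marked sites within distance $Kr_0$ of $D$ that are more than $m_0^{1/8}$ apart.

A particle of generation $m_0$ of system $1$ or $2$ is \emph{good} if
\begin{itemize}
\item its family is large and $K$-confined,
\item it lies within $Kr_0$ of its ancestor, and
\item no initial particle of the other system lies within $m_0^{1/8}$ of its ancestor.
\end{itemize}
Each of the two systems is independent of the initial configuration of the other. By \eqref{E:conf} and \eqref{E:large}, the expected number of particles that are not good is at most $C\Lambda(K^{-1}+m_0^{-1/8})$. A cube containing good particles of both systems is split. Hence
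\begin{equation}\label{E:overlap}
\E\sum_{D\in\mathcal D_{r_0}}Y^1_{m_0}(D)\wedge Y^2_{m_0}(D)\leq C\Lambda\big(K^{-1}+m_0^{-1/8}\big)+\E\sum_{D\text{ split}}Y^1_{m_0}(D).
\end{equation}

\emph{Step 3: split cubes are rare.} This step involves only the system $L$. Call one of its families, with ancestor at $z$, \emph{isolated} if $(L_{m_j}-L^z_{m_j})(B(z,9Ar_j))\leq v_j$ for all $j$. By Mecke's formula, in the expectation of a sum over families, $L-L^z$ can be replaced by a copy of $L$ independent of $L^z$. Since $\E L_m(y)\leq2m\beta/\sqrt{m_0}$, this copy violates isolation with probability at most
\begin{equation}\label{E:iso}
C\sum_j\frac{(Ar_j)^3\,m_j\,\beta}{v_j\sqrt{m_0}}=CA^3K\beta\sum_j2^{-j/5}\leq CA^3K\beta .
\end{equation}
The convergence of this series is where $d=3$ is used.

Suppose that the family of $z$ is $A$-confined and isolated. Then no marked site $x$ satisfies $2Ar_J<|x-z|\leq8Ar_0$. Indeed, for such an $x$ there is $j$ with $2Ar_j<|x-z|\leq8Ar_j$. The ball $B(x,Kr_j)$ is then contained in $B(z,9Ar_j)\setminus B(z,Ar_j)$, so $L_{m_j}(B(x,Kr_j))\leq2v_j$.

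Let $D^*$ be the $2Kr_0$-neighborhood of $D$. Call a particle of generation less than $m_0$ \emph{exposed} if it lies in $D^*$ for some split cube $D$. Suppose that an exposed particle lies within $Ar_0$ of its ancestor $z$, and that its family is $A$-confined and isolated. The two marked sites of $D$ are then within $6Ar_0$ of $z$, and hence within $2Ar_J$ of $z$. This is impossible once $n$ is so large that $4Am_0^{1/10}\leq m_0^{1/8}$. By \eqref{E:conf} and \eqref{E:iso}, the expected number of exposed particles is therefore at most $C\Lambda m_0K(A^{-2}+A^3\beta)$.

If $D$ is split, the case $j=0$ in the definition of a marked site shows that $D^*$ contains at least $3m_0^2/K$ exposed particles. Each site belongs to at most $CK^3$ of the sets $D^*$. Thus
\[
\E\,\#\{\text{split cubes}\}\leq C\Lambda m_0^{-1}K^5\big(A^{-2}+A^3\beta\big).
\]

\emph{Step 4: conclusion.} We have $\E Y^1_{m_0}(D)\leq\beta m_0$ for each cube. The second moment formula for Poisson sums then gives
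\[
\sum_D\E\big[Y^1_{m_0}(D)^2\big]\leq\Lambda\beta m_0+\Lambda(1+m_0)\leq3\Lambda m_0 .
\]
By the Cauchy--Schwarz inequality, the right-hand side of \eqref{E:overlap} is at most
\[
C\Lambda\Big(K^{-1}+m_0^{-1/8}+K^{5/2}\big(A^{-2}+A^3\beta\big)^{1/2}\Big).
\]
Choose $K$ large, then $A$ large, and then $t$ small, so that this is below $\Lambda/2$ for all large $n$. Dividing by $n$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}(b)]
Suppose that some solution has the form $X=F(W)$. By Theorem \ref{T:euler}, $(X^{1,n},X^{2,n},W^n)$ converges in law along a subsequence of the powers of $4$. In the limit $(X^1,X^2,W)$, each pair $(X^i,W)$ has the law of $(F(W),W)$, so $X^1=X^2$. Take $t$ as in Proposition \ref{P:three}. The mean measure of $X^1_t$ has density $P_t\mu$, so $X^1_t$ almost surely gives no mass to the boundaries of the cubes of $\mathcal D_{\sqrt t}$. By Fatou's lemma, along the subsequence,
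\[
\liminf_n\;\E\sum_{D\in\mathcal D_{\sqrt t}}X^{1,n}_t(D)\wedge X^{2,n}_t(D)\geq\E X^1_t(1)=\mu(1).
\]
This contradicts Proposition \ref{P:three}, so no solution is strong. In particular, two conditionally independent copies of $X$ given $W$ are solutions driven by the same noise that differ with positive probability.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CPU13} M.~E. Caballero, J.~L. P\'erez Garmendia and G. Uribe Bravo, \emph{A Lamperti-type representation of continuous-state branching processes with immigration}, Ann. Probab. \textbf{41} (2013).

\bibitem{CPU17} M.~E. Caballero, J.~L. P\'erez Garmendia and G. Uribe Bravo, \emph{Affine processes on $\R_+^m\times\R^n$ and multiparameter time changes}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{53} (2017).

\bibitem{DF} P. Diaconis and W. Fulton, \emph{A growth model, a game, an algebra, Lagrange inversion, and characteristic classes}, Rend. Sem. Mat. Univ. Politec. Torino \textbf{49} (1991).

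\bibitem{Ka} J. Kallsen, \emph{A didactic note on affine stochastic volatility models}, in: From Stochastic Calculus to Mathematical Finance, Springer, 2006.

\bibitem{KS} N. Konno and T. Shiga, \emph{Stochastic partial differential equations for some measure-valued diffusions}, Probab. Theory Related Fields \textbf{79} (1988).

\bibitem{KuOS} T.~G. Kurtz, \emph{The optional sampling theorem for martingales indexed by directed sets}, Ann. Probab. \textbf{8} (1980).

\bibitem{Ku80} T.~G. Kurtz, \emph{Representations of Markov processes as multiparameter time changes}, Ann. Probab. \textbf{8} (1980).

\bibitem{Ku14} T.~G. Kurtz, \emph{Weak and strong solutions of general stochastic models}, Electron. Commun. Probab. \textbf{19} (2014); arXiv:1305.6747.

\bibitem{LZ} S.~P. Lalley and X. Zheng, \emph{Spatial epidemics and local times for critical branching random walks in dimensions 2 and 3}, Probab. Theory Related Fields \textbf{148} (2010).

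\bibitem{La} J. Lamperti, \emph{Continuous state branching processes}, Bull. Amer. Math. Soc. \textbf{73} (1967).

\bibitem{LD} P. Le Doussal, \emph{Equivalence of mean-field avalanches and branching diffusions: from the Brownian force model to the super-Brownian motion}, J. Phys. A \textbf{55} (2022).

\bibitem{LW} P. Le Doussal and K.~J. Wiese, \emph{Avalanche dynamics of elastic interfaces}, Phys. Rev. E \textbf{88} (2013).

\bibitem{Mi} A.~A. Middleton, \emph{Asymptotic uniqueness of the sliding state for charge-density waves}, Phys. Rev. Lett. \textbf{68} (1992).

\bibitem{MMP} C. Mueller, L. Mytnik and E. Perkins, \emph{Nonuniqueness for a parabolic SPDE with $\frac34-\ep$-H\"older diffusion coefficients}, Ann. Probab. \textbf{42} (2014).

\bibitem{MP} L. Mytnik and E. Perkins, \emph{Pathwise uniqueness for stochastic heat equations with H\"older continuous coefficients: the white noise case}, Probab. Theory Related Fields \textbf{149} (2011).

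\bibitem{NU} \emph{Pathwise nonuniqueness among nonnegative solutions to the density SPDE of super-Brownian motion}, preprint, arXiv:2612.17220 (2026).

\bibitem{Pe} E. Perkins, \emph{Dawson--Watanabe superprocesses and measure-valued diffusions}, Lecture Notes in Math. \textbf{1781}, Springer, 2002.

\bibitem{RU} M. Ram\'irez and G. Uribe Bravo, \emph{The sticky L\'evy process as a solution to a time change equation}, arXiv preprint (2023).

\bibitem{Re} M. Reimers, \emph{One dimensional stochastic partial differential equations and the branching measure diffusion}, Probab. Theory Related Fields \textbf{81} (1989).

\bibitem{SS} O. Schramm and S. Sheffield, \emph{A contour line of the continuum Gaussian free field}, Probab. Theory Related Fields \textbf{157} (2013).

\bibitem{Su} S. Sugitani, \emph{Some properties for the measure-valued branching diffusion processes}, J. Math. Soc. Japan \textbf{41} (1989).

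\bibitem{Wa} S. Watanabe, \emph{A limit theorem of branching processes and continuous state branching processes}, J. Math. Kyoto Univ. \textbf{8} (1968).

\bibitem{Xi} J. Xiong, \emph{Super-Brownian motion as the unique strong solution to an SPDE}, Ann. Probab. \textbf{41} (2013).

\end{thebibliography}

\end{document}
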